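\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.2cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\Cs}{\mathcal C_\star}
\newcommand{\sE}{\mathsf E}
\newcommand{\sd}{\mathsf d}
\newcommand{\se}{\mathsf e}
\newcommand{\sr}{\mathsf r}
\newcommand{\Hd}{\dot{\mathrm H}^1}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\supp}{supp}

\title{A Pr\'ekopa--Leindler inequality for the Coulomb energy and the spectral gap\\ of the Poisson--Nernst--Planck system with convex confinement}
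\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Coulomb energy on $\R^d$ is not displacement convex if $d\ge2$. We prove that the convexity inequality nevertheless holds between any two compactly supported measures of equal mass, provided the optimal transport plan is replaced by another coupling. Equivalently, the minimal electrostatic energy satisfies a Pr\'ekopa--Leindler inequality with respect to the external potential. For every confinement with $D^2\phi\ge\kappa\,\mathrm{Id}$, this yields Coulomb versions of the logarithmic Sobolev, Talagrand and Brascamp--Lieb inequalities, with optimal constants. We then consider the Poisson--Nernst--Planck system, whose spectral gap was conjectured by X.~Li to be at least $\kappa$. For potentials with bounded Hessian, and without any symmetry, we prove this bound up to a factor independent of the mass. We obtain the optimal constant $\kappa$ in the limit of vanishing Debye length. The exact inequality at a fixed Debye length remains open.
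\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The model}

Let $d\ge2$. A cloud of identical charges of total mass $M>0$, which diffuse, repel each other and are trapped by a potential $\phi$, obeys the Poisson--Nernst--Planck system
\begin{equation}\label{PNP}
\partial_tn=\Delta n+\nabla\cdot\big(n\,\nabla(c+\phi)\big)\,,\qquad c=G_d*n\,,\qquad x\in\R^d\,,\ t>0\,.
\end{equation}
Here $G_d(x)=g_d(|x|)$, with $g_2(r)=-\frac1{2\pi}\log r$ and $g_d(r)=r^{2-d}/\big((d-2)\,|\mathbb S^{d-1}|\big)$ if $d\ge3$. Unless otherwise indicated, integrals are taken on $\R^d$ with respect to Lebesgue's measure.

\emph{Assumptions on the potential.} Our results on~\eqref{PNP} are stated under the condition
\begin{equation}\label{H}\tag{H}
\phi\in C^2(\R^d)\,,\qquad D^2\phi\ge\kappa\,\mathrm{Id}\,,\qquad\Delta\phi\le\Lambda\,\kappa\,,
\end{equation}
for some $\kappa>0$ and $\Lambda\ge d$.

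\emph{Energies.} Let $\cM$ be the set of compactly supported nonnegative measures of mass $M$. The Coulomb energy, without and with an external potential, is
\[
\cE[\rho]:=\frac12\iint G_d(x-y)\,d\rho(x)\,d\rho(y)\,,\qquad\cE_V[\rho]:=\cE[\rho]+\int V\,d\rho\,.
\]
The minimizer of $\cE_\phi$ on $\cM$ is the \emph{equilibrium measure}, denoted by $m$. The free energy of~\eqref{PNP} and its dissipation are
\[
\cF[n]:=\int n\log n+\cE_\phi[n]\,,\qquad\cI[n]:=\int n\,\big|\nabla(\log n+c+\phi)\big|^2\,.
\]
The stationary state $n_\infty$ minimizes $\cF$ among densities of mass $M$. It has Gaussian decay, and $\log n_\infty+G_d*n_\infty+\phi$ is constant. See~\cite[Section~2]{Li}, where the argument given for $d=3$ also applies if $d>3$.

\emph{Spectral gap.} For $f\in\mathrm L^2(n_\infty\,dx)$ with $\int f\,n_\infty=0$, set $G:=G_d*(f\,n_\infty)$, $u:=f+G$ and
\begin{equation}\label{Q}
Q_1[f]:=\int f^2\,n_\infty+\int|\nabla G|^2=\int f\,u\,n_\infty\,,\qquad Q_2[f]:=\int|\nabla u|^2\,n_\infty\,.
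\end{equation}
The spectral gap is $\Cs=\Cs(\phi,M):=\inf Q_2/Q_1$. For $d=2$ or $3$, Li~\cite{Li} proved that solutions of~\eqref{PNP} with data in $\mathrm L^2(n_\infty^{-1}dx)$ satisfy $\int|n-n_\infty|^2/n_\infty=O(e^{-2\,\Cs t})$, and that $\Cs=\kappa$ if $\phi=\frac\kappa2|x|^2$. The concluding section of~\cite{Li} contains the conjecture
\begin{equation}\label{Conj}
D^2\phi\ge\kappa\,\mathrm{Id}\quad\Longrightarrow\quad\Cs\ge\kappa\,.
\end{equation}
The general lower bound for $\Cs$ in~\cite{Li} is the Poincar\'e constant of $n_\infty$. Under~\eqref{H} it tends to $0$ as $M\to+\infty$, because $n_\infty$ stays bounded and therefore spreads out.

\subsection{Main results}

Bounds like~\eqref{Conj} usually come from convexity along optimal transport, which fails for $\cE$. Our main result is that the convexity inequality always holds along some other coupling. For $\theta\in(0,1)$, we write $z_\theta=z_\theta(x,y):=(1-\theta)\,x+\theta\,y$.

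\begin{thm}\label{Thm:Main}
Let $d\ge2$, $\theta\in(0,1)$ and $\rho_0$, $\rho_1\in\cM$. There is a coupling $\pi$ of $\rho_0$ and $\rho_1$ whose image $\rho_\theta$ under $z_\theta$ satisfies
\[
\cE[\rho_\theta]\le(1-\theta)\,\cE[\rho_0]+\theta\,\cE[\rho_1]\,.
\]
\end{thm}

The coupling may depend on $\theta$. The dual form of Theorem~\ref{Thm:Main} is a Pr\'ekopa--Leindler inequality: if
\begin{equation}\label{PLhyp}
W(z_\theta)\le(1-\theta)\,V_0(x)+\theta\,V_1(y)
\end{equation}
for all $x$ and $y$, then $\inf_\cM\cE_W\le(1-\theta)\inf_\cM\cE_{V_0}+\theta\inf_\cM\cE_{V_1}$. No convexity of the potentials is involved. We deduce that, in the absence of diffusion, the three basic inequalities for uniformly log-concave measures have exact Coulomb counterparts.

\begin{thm}\label{Thm:Zero}
Let $d\ge2$, $M>0$ and $\phi\in C^2(\R^d)$ with $D^2\phi\ge\kappa\,\mathrm{Id}$, $\kappa>0$.
\begin{enumerate}[label=(\roman*)]
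\item If $\rho\in\cM$ has a bounded density, then
\[
\cE_\phi[\rho]-\cE_\phi[m]\le\frac1{2\kappa}\int\big|\nabla(G_d*\rho+\phi)\big|^2\,d\rho\,.
\]
\item Let $\mathsf b(x,y):=\phi(y)-\phi(x)-\nabla\phi(x)\cdot(y-x)$. For any $\rho\in\cM$, there is a coupling $\pi$ of $m$ and $\rho$ such that
\[
\frac\kappa2\int|x-y|^2\,d\pi\le\int\mathsf b\,d\pi\le\cE_\phi[\rho]-\cE_\phi[m]\,.
\]
\item For any $g\in\mathrm H^1_{\rm loc}(\R^d)$, there is $H\in\mathrm H^1_{\rm loc}(\R^d)$ such that $H=g$ $m$-a.e. and
\[
\int|\nabla H|^2\le\int(D^2\phi)^{-1}\nabla g\cdot\nabla g\;dm\,.
\]
\end{enumerate}
\end{thm}

The constants are optimal: take $\phi=\frac\kappa2|x|^2$, a translate of $m$ for $\rho$, and a linear function for $g$. Statement~(iii) contains the analogue of~\eqref{Conj} without diffusion. With diffusion, we obtain~\eqref{Conj} up to a factor which does not depend on the mass.

\begin{thm}\label{Thm:Uniform}
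Let $d\ge2$. There is $c_0=c_0(d,\Lambda)>0$ such that $\Cs(\phi,M)\ge c_0\,\kappa$ for any $\phi$ satisfying~\eqref{H} and any $M>0$.
\end{thm}

The factor disappears when the mass is large and $\Delta\phi$ varies slowly.

\begin{thm}\label{Thm:Sharp}
Let $d\ge2$ and let $(\phi_j)$ satisfy~\eqref{H} with fixed $\kappa$ and $\Lambda$. If
\begin{equation}\label{Slow}
M_j\to+\infty\qquad\mbox{and}\qquad\sup_{|x-y|\le1}\big|\Delta\phi_j(x)-\Delta\phi_j(y)\big|\to0\,,
\end{equation}
then $\liminf_{j\to+\infty}\Cs(\phi_j,M_j)\ge\kappa$.
\end{thm}

The main example is the limit of vanishing Debye length $\eps\to0$ in
\[
\partial_tn=\eps^2\Delta n+\nabla\cdot\big(n\,\nabla(c+V)\big)\,,
\]
with fixed mass $M$ and any fixed $V$ which satisfies~\eqref{H} and has a uniformly continuous Laplacian. After a dilation, this is~\eqref{PNP} with potential $\eps^{-2}V(\eps x)$ and mass $\eps^{-d}M$. The constant in Theorem~\ref{Thm:Sharp} is optimal. Indeed, let $\phi$ be any positive quadratic form and let $\kappa$ be the least eigenvalue of $D^2\phi$. Translation along a corresponding eigenvector gives $\Cs\le\kappa$, as in~\cite{Li}. Hence $\Cs\to\kappa$ as $M\to+\infty$ for every anisotropic harmonic trap.

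Finally, the rate $2\kappa$ also governs the nonlinear flow far from equilibrium.

\begin{cor}\label{Cor:Nonlinear}
Assume~\eqref{H} and $M\ge\kappa^{1-d/2}$. There is $C=C(d,\Lambda)$ such that any bounded density $n$ of mass $M$ with finite second moment satisfies
\[
\cF[n]-\cF[n_\infty]\le\frac1{2\kappa}\,\cI[n]+C\,M\,.
\]
If $d=2$ or $3$, the solutions constructed in~\cite{Li} satisfy $\cF[n(t)]-\cF[n_\infty]\le e^{-2\kappa t}\big(\cF[n(0)]-\cF[n_\infty]\big)+C\,M$.
\end{cor}

For comparison, translating $n_\infty$ by a distance $M^{1/d}$ raises $\cF$ by an amount of order $M^{1+2/d}$.

\subsection{Strategy of proof}

We differentiate the Pr\'ekopa--Leindler inequality with respect to the mass. It then becomes an inequality between three Lagrange multipliers, which we read off the two-point function
\[
\Phi(x,y)=(1-\theta)\,c_0(x)+\theta\,c_1(y)-c(z_\theta)
\]
built from three electrostatic potentials. We restrict $\Phi$ to the pairs $(x,y)$ at which the capacitary potentials of the first two supports take a common value $s$. The maximum of $\Phi$ turns out to be convex in $s$. This transfers the problem to infinity, where only the convexity of $r\mapsto g_d(r)$ is needed.

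Theorem~\ref{Thm:Zero} has geometric consequences which do not depend on $M$. The support of $m$ has no thin parts, and the total potential has no secondary well outside of it. They imply two-sided bounds on $n_\infty$, and then Theorem~\ref{Thm:Uniform}.

For Theorem~\ref{Thm:Sharp}, we have to exclude slow modes living in the boundary layer of the cloud. A blow-up reduces this question to a planar layer, where a flat version of the chiral flux of~\cite{Li} gives the threshold $\Delta\phi/2\ge\kappa$. An eigenfunction below this threshold is thus an approximate eigenfunction of the problem without diffusion, to which Theorem~\ref{Thm:Zero}~(iii) applies.

\subsection{Related results}

Displacement convexity was introduced in~\cite{McCann} and used for rates of equilibration in~\cite{CMV}. Our passage from Theorem~\ref{Thm:Main} to Theorem~\ref{Thm:Zero} follows the scheme of~\cite{BL,OV}. On the real line the logarithmic energy is displacement convex, which leads to the free functional inequalities of~\cite{LP}. For $d\ge2$, Chafa\"i, Hardy and Ma\"ida~\cite{CHM} proved transport inequalities for the distance $W_1$ and asked for $W_2$ and logarithmic Sobolev versions. Theorem~\ref{Thm:Zero} provides them for all uniformly convex potentials of class $C^2$. Rates of convergence for the Coulomb flow without diffusion were obtained for radial confinements in~\cite{ST} and on the torus in~\cite{CCCF}.

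For potentials with values in $\{0,+\infty\}$, our Pr\'ekopa--Leindler inequality is the Brunn--Minkowski inequality for capacity. That case is known: it is due to Borell~\cite{Borell} for convex bodies and to Akman~\cite{Akman} for compact sets, see also~\cite{CL} for Riesz capacities. Maximum principles on the set where two values of a harmonic function coincide, together with the use of a rotation as in Lemma~\ref{Lem:Gauss}, go back to Rosay and Rudin~\cite{RR}, see also~\cite{Weinkove}. The differentiation of equilibrium problems with respect to the mass appears in~\cite{BR}.

For Coulomb particle systems, functional inequalities which are uniform in the number of particles have recently been proved for the Ginibre ensemble~\cite{Chafai} and in the mean-field regime~\cite{BM,Rosenzweig,GLNW}. Here the issue is uniformity in the strength of the interaction, for a general convex trap. The convergence of $n_\infty$ to $m$ at low temperature was quantified in~\cite{AS}. We are not aware of an earlier lower bound on $\Cs$ which is uniform in $M$ for the class~\eqref{H}.

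\subsection{Outline}

Theorems~\ref{Thm:Main} and~\ref{Thm:Zero} are proved in Section~\ref{Sec:PL}. Section~\ref{Sec:Stat} contains the estimates on $m$ and $n_\infty$. The results on~\eqref{PNP} are proved in Section~\ref{Sec:Gap}.

\section{Convexity of the Coulomb energy}\label{Sec:PL}

\subsection{Equilibrium measures}\label{Sec:Eq}

We recall some classical facts, see~\cite{Landkof,Serfaty}. The energy $\cE$ is weakly lower semicontinuous on the measures carried by a fixed compact set. It is nonnegative on differences of elements of $\cM$ with finite energy. Hence it is convex on $\cM$ and, if $\cE[\rho]<\infty$,
\begin{equation}\label{Tangent}
\cE[\rho']\ge\cE[\rho]+\int G_d*\rho\;d(\rho'-\rho)\qquad\forall\,\rho'\in\cM\,.
\end{equation}

Let $B$ be a closed ball and $V\in C(B)$. We denote by $\sE_M(V)$ the minimum of $\cE_V$ over the measures of mass $M$ on $B$. The minimizer $\rho$ is unique. Its potential $c=G_d*\rho$ is continuous, and there is a constant $\lambda_M(V)$ such that
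\begin{equation}\label{Frostman}
c+V\ge\lambda_M(V)\quad\mbox{on }B\,,\qquad c+V=\lambda_M(V)\quad\mbox{on }\supp\rho\,.
\end{equation}
To be precise, Frostman's theorem gives ``$\ge$'' a.e.\ on $B$ and ``$\le$'' on $\supp\rho$. The first inequality extends to all of $B$, because a superharmonic function has a Lebesgue point wherever it is finite. Then $c$ is continuous on $\supp\rho$, hence on $\R^d$ by the continuity principle.

The function $s\mapsto\sE_s(V)/s$ is the minimum of $s\,\cE[\sigma]+\int V\,d\sigma$ over probability measures $\sigma$ on $B$. It is therefore concave, and bounded near $s=0$. So $s\mapsto\sE_s(V)$ is locally Lipschitz on $(0,\infty)$. If $\rho$ is the minimizer of mass $s$, then $s'\mapsto\cE_V[s'\rho/s]$ touches $s'\mapsto\sE_{s'}(V)$ from above at $s'=s$, with slope $\frac1s\int(c+V)\,d\rho$. Consequently,
\begin{equation}\label{dM}
\frac d{ds}\sE_s(V)=\lambda_s(V)\quad\mbox{for a.e. }s>0\,,\qquad\lim_{s\to0_+}\sE_s(V)=0\,.
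\end{equation}

For $\phi$ as in Theorem~\ref{Thm:Zero}, the measure $m$ is described by an obstacle problem. With a suitable constant $\lambda$,
\begin{equation}\label{Obstacle}
\zeta:=G_d*m+\phi-\lambda\ge0\,,\qquad\zeta\in\mathrm W^{2,p}_{\rm loc}\quad\forall\,p<\infty\,,\qquad m=\Delta\phi\;\ind_{\{\zeta=0\}}\,.
\end{equation}

Finally, let $\Hd:=\{H\in\mathrm H^1_{\rm loc}:\nabla H\in\mathrm L^2\}$. Gradients of test functions are dense in $\nabla\Hd$, and $e^{-|x|}dx$ satisfies a Poincar\'e inequality. It follows that $\Hd\subset\mathrm L^2(e^{-|x|}dx)$. Moreover, if $\int h=0$ and $\int h^2e^{|x|}<\infty$, then $G_d*h\in\Hd$ and
\begin{equation}\label{IBP}
\int h\,H=\int\nabla(G_d*h)\cdot\nabla H\qquad\forall\,H\in\Hd\,.
\end{equation}

\subsection{A two-point maximum principle}

\begin{lem}\label{Lem:Gauss}
For any $p$, $q\in\R^d$, there is a nonzero centered Gaussian vector $(\xi,\eta)$ in $\R^d\times\R^d$ such that $p\cdot\xi=q\cdot\eta$, and such that every linear combination $\alpha\,\xi+\beta\,\eta$ has a covariance matrix proportional to the identity.
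\end{lem}

\begin{proof}
If $p=0$, take $\eta=0$ and a standard Gaussian vector $\xi$. The case $q=0$ is symmetric. Otherwise, let $P$ be a plane containing $p$ and $q$, and let $O$ be the rotation of $P$, of angle $\vartheta$, which sends $p/|p|$ to $q/|q|$. Take independent standard Gaussian vectors $N$ in $P$ and $N'$, $N''$ in $P^\perp$, and set
\[
\xi:=\frac{N+N'}{|p|}\,,\qquad\eta:=\frac{O\,N+\cos\vartheta\,N'+\sin\vartheta\,N''}{|q|}\,.
\]
Then $p\cdot\xi=p\cdot N/|p|=q\cdot\eta$, and both vectors are isotropic. Since $O+O^T=2\cos\vartheta\,\mathrm{Id}_P$, we also have $\mathbb E(\xi\otimes\eta+\eta\otimes\xi)=2\cos\vartheta\,|p|^{-1}|q|^{-1}\,\mathrm{Id}$.
\end{proof}

\begin{prop}\label{Prop:TwoPoint}
Let $\rho_0$, $\rho_1$, $\rho\in\cM$ have continuous potentials $c_0$, $c_1$, $c$. Then the maximum of
\[
\Phi(x,y):=(1-\theta)\,c_0(x)+\theta\,c_1(y)-c(z_\theta)
\]
on $\supp\rho_0\times\supp\rho_1$ is nonnegative.
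\end{prop}

\begin{proof}
Assume that it is negative. After mollifying $\rho$, we may suppose that $c$ is smooth. By continuity, there are $\gamma>0$ and finite unions of closed balls $K_i\supset\supp\rho_i$ such that $\Phi\le-\gamma$ on $K_0\times K_1$.

\emph{Step 1: capacitary potentials.} Let $v_i$ be the potential of the probability measure of least energy on $K_i$. Since $K_i$ is regular for the Dirichlet problem, $v_i$ is continuous, and it is constant on $K_i$. We write this constant as $g_d(a_i)$, with $a_i>0$. Let
\[
\omega_i:=g_2(a_i)-v_i\,,\quad s_*:=+\infty\quad\mbox{if }d=2\,,\qquad\omega_i:=1-\frac{v_i}{g_d(a_i)}\,,\quad s_*:=1\quad\mbox{if }d\ge3\,.
\]
The function $\omega_i$ is positive and harmonic in the unbounded component of $\R^d\setminus K_i$. It vanishes elsewhere and tends to $s_*$ at infinity. For $0<s<s_*$, its level sets are compact and nonempty, and we define
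\[
F(s):=\max\big\{\Phi(x,y)\,:\,\omega_0(x)=\omega_1(y)=s\big\}\,.
\]
As $s\to0$, these level sets accumulate only on $K_i$, so that $\limsup_{s\to0}F(s)\le-\gamma$.

\emph{Step 2: $F$ is convex.} Fix $0<s_1<s_2<s_*$, $\beta\in\R$, $\eps>0$ and $k>0$. On the compact set $\{s_1\le\omega_0\le s_2\}\times\{s_1\le\omega_1\le s_2\}$, consider
\[
\Psi(x,y):=\Phi(x,y)-\beta\,\omega_0(x)-k\,\big(\omega_0(x)-\omega_1(y)\big)^2+\eps\,\big(|x|^2+|y|^2\big)\,.
\]
At a point where $\omega_0(x)$ and $\omega_1(y)$ both lie in $(s_1,s_2)$, apply Lemma~\ref{Lem:Gauss} with $p=\nabla\omega_0(x)$ and $q=\nabla\omega_1(y)$. Let $\sigma^2\,\mathrm{Id}$ be the covariance of $z_\theta(\xi,\eta)$. We average the second derivative of $\Psi$ in the direction $(\xi,\eta)$. The Hessians of $c_0$, $c_1$, $\omega_0$ and $\omega_1$ contribute multiples of their traces, which vanish. What remains is
\[
\mathbb E\,D^2\Psi\big((\xi,\eta),(\xi,\eta)\big)=-\sigma^2\,\Delta c(z_\theta)-2k\,\mathbb E(p\cdot\xi-q\cdot\eta)^2+2\eps\,\mathbb E\big(|\xi|^2+|\eta|^2\big)>0\,,
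\]
because $\Delta c\le0$ and $p\cdot\xi=q\cdot\eta$. Hence, at a maximum point of $\Psi$, one of $\omega_0(x)$, $\omega_1(y)$ belongs to $\{s_1,s_2\}$. As $k\to+\infty$, the maximum points accumulate on $\{\omega_0(x)=\omega_1(y)\}$. Letting then $\eps\to0$, we get
\[
F(s)-\beta\,s\le\max_{i=1,2}\big(F(s_i)-\beta\,s_i\big)\qquad\forall\,s\in[s_1,s_2]\,.
\]
Since $\beta$ is arbitrary, $F$ is convex.

\emph{Step 3: behaviour at infinity.} Let $R:=e^{2\pi s}$ if $d=2$ and $R:=(1-s)^{-1/(d-2)}$ if $d\ge3$. Since $v_i(x)=g_d(|x|)+O(|x|^{1-d})$, we have $|x|=a_i\,R\,(1+o(1))$ on $\{\omega_i=s\}$ as $s\to s_*$.

If $d\ge3$, then $c\ge0$ gives $\limsup_{s\to1}F(s)\le0$, so that $F(s)\le-\gamma\,(1-s)$ by convexity. If $d=2$, then $c(z)\ge-\frac M{2\pi}\log(C+|z|)$, while $c_i=-\frac M{2\pi}\log R+O(1)$ on $\{\omega_i=s\}$. Thus $F$ is bounded from above at infinity and, being convex, it is nonincreasing. In both cases,
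\begin{equation}\label{Fbound}
F(s)\le-\gamma\,R^{2-d}\,.
\end{equation}
For $s$ close to $s_*$, choose $x\in\{\omega_0=s\}$ and $y\in\{\omega_1=s\}$ on the same half-line from the origin. The three measures have mass $M$, hence
\[
\Phi(x,y)=M\,R^{2-d}\Big((1-\theta)\,g_d(a_0)+\theta\,g_d(a_1)-g_d\big((1-\theta)\,a_0+\theta\,a_1\big)+o(1)\Big)\,.
\]
Since $g_d$ is convex, this contradicts~\eqref{Fbound}.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm:Main}}

Let $B$ be a closed ball containing the supports of $\rho_0$ and $\rho_1$.

\emph{Step 1: the Pr\'ekopa--Leindler inequality.} Let $V_0$, $V_1$, $W\in C(B)$ satisfy~\eqref{PLhyp} on $B\times B$. Apply Proposition~\ref{Prop:TwoPoint} to the three minimizers with a common mass $s>0$. By~\eqref{Frostman} and~\eqref{PLhyp},
\[
\Phi\le(1-\theta)\,\lambda_s(V_0)+\theta\,\lambda_s(V_1)-\lambda_s(W)
\]
on the product of the first two supports. The right-hand side is therefore nonnegative. Integrating in $s$ with the help of~\eqref{dM}, we obtain
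\begin{equation}\label{PL}
\sE_M(W)\le(1-\theta)\,\sE_M(V_0)+\theta\,\sE_M(V_1)\,.
\end{equation}

\emph{Step 2: duality.} By the Fenchel--Moreau theorem, $\cE[\rho]=\sup_{W\in C(B)}\big(\sE_M(W)-\int W\,d\rho\big)$ for any measure $\rho$ of mass $M$ on $B$. The couplings of $\rho_0$ and $\rho_1$ form a weakly compact convex set, and $\sE_M$ is concave and continuous. The minimax theorem gives
\[
\min_\pi\cE[\rho_\theta]=\sup_{W\in C(B)}\Big(\sE_M(W)-\max_\pi\int W(z_\theta)\,d\pi\Big)\,.
\]
By Kantorovich duality, the last maximum is the infimum of $(1-\theta)\int V_0\,d\rho_0+\theta\int V_1\,d\rho_1$ over the pairs in $C(B)$ satisfying~\eqref{PLhyp}. We conclude with~\eqref{PL} and $\sE_M(V_i)\le\cE[\rho_i]+\int V_i\,d\rho_i$.\qed

\subsection{Proof of Theorem~\ref{Thm:Zero}}

If $\pi_\theta$ is the coupling of Theorem~\ref{Thm:Main}, then
\begin{equation}\label{Conv}
\cE_\phi[\rho_\theta]+\int\big((1-\theta)\,\phi(x)+\theta\,\phi(y)-\phi(z_\theta)\big)\,d\pi_\theta\le(1-\theta)\,\cE_\phi[\rho_0]+\theta\,\cE_\phi[\rho_1]\,.
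\end{equation}
Assume that $\rho_0$ has a bounded density, so that $U:=G_d*\rho_0+\phi$ is of class $C^1$. By~\eqref{Tangent}, we have $\cE_\phi[\rho_\theta]\ge\cE_\phi[\rho_0]+\int\big(U(z_\theta)-U(x)\big)\,d\pi_\theta$. We insert this in~\eqref{Conv}, divide by $\theta$ and let $\theta\to0$. The integrands converge uniformly on compact sets. Hence any weak limit point $\pi$ of $(\pi_\theta)$ satisfies
\begin{equation}\label{Above}
\cE_\phi[\rho_1]\ge\cE_\phi[\rho_0]+\int\big(\nabla U(x)\cdot(y-x)+\mathsf b(x,y)\big)\,d\pi\,.
\end{equation}
Since $\mathsf b\ge\frac\kappa2|x-y|^2$, the integrand is at least $-\frac1{2\kappa}|\nabla U(x)|^2$. With $(\rho_0,\rho_1)=(\rho,m)$, this is~(i). With $(\rho_0,\rho_1)=(m,\rho)$, we have $\nabla U=\nabla\zeta=0$ on $\supp m$ by~\eqref{Obstacle}, and we get~(ii).

To prove~(iii), let $h=f\,m$, where $f$ is bounded and $\int h=0$, and let $G_h:=G_d*h$. For small $\eps>0$, the measure $\rho=m+\eps\,h$ belongs to $\cM$ and $\cE_\phi[\rho]-\cE_\phi[m]=\frac{\eps^2}2\int|\nabla G_h|^2$. If $g\in C_c^\infty(\R^d)$, then~(ii) gives
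\[
\eps^2\int g\,h=\eps\int\big(g(y)-g(x)\big)\,d\pi\le\int\sup_y\big(\eps\,g(y)-\eps\,g(x)-\mathsf b(x,y)\big)\,dm(x)+\frac{\eps^2}2\int|\nabla G_h|^2\,.
\]
The supremum is attained for $|y-x|=O(\eps)$. It is thus equal to $\frac{\eps^2}2(D^2\phi)^{-1}\nabla g\cdot\nabla g\,(x)+o(\eps^2)$, uniformly on $\supp m$. We let $\eps\to0$ and optimize over the multiples of $h$:
\[
\Big(\int g\,h\Big)^2\le\int(D^2\phi)^{-1}\nabla g\cdot\nabla g\;dm\ \int|\nabla G_h|^2\,.
\]
As $m$ has a bounded, compactly supported density, this extends to $g\in\mathrm H^1_{\rm loc}$. The Riesz representation theorem in $\nabla\Hd$ provides $H\in\Hd$ which obeys the bound of~(iii) and satisfies $\int g\,h=\int\nabla H\cdot\nabla G_h$ for all such $h$. By~\eqref{IBP}, $g-H$ is constant $m$-a.e., and we add this constant to $H$.\qed

\section{Uniform estimates on the stationary state}\label{Sec:Stat}

From now on we assume~\eqref{H}. Replacing $n(x)$ by $\kappa^{-1}n(x/\sqrt\kappa)$ and $\phi(x)$ by $\phi(x/\sqrt\kappa)$ changes $(\kappa,M,\Cs)$ into $(1,\kappa^{d/2-1}M,\Cs/\kappa)$. \emph{We therefore take $\kappa=1$.} Unless otherwise specified, constants depend only on $d$ and $\Lambda$. We write
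\[
K:=\supp m\,,\qquad\sd(x):=\mathrm{dist}(x,K)\,.
\]

\subsection{The total potential}

\begin{lem}\label{Lem:Zeta}
The function $\zeta$ of~\eqref{Obstacle} satisfies $\frac12\,\sd^2\le\zeta\le C\,\sd^2$ and $|\nabla\zeta|^2\ge2\,\zeta$ on $\R^d$. In particular, $K=\{\zeta=0\}$.
\end{lem}

\begin{proof}
Let $\sigma\in\cM$ have a bounded density and let $\rho:=(1-\eps)\,m+\eps\,\sigma$. Since $\zeta$ and $\nabla\zeta$ vanish on $K$,
\[
\cE_\phi[\rho]-\cE_\phi[m]=\eps\int\zeta\,d\sigma+O(\eps^2)\,,\qquad\int\big|\nabla(G_d*\rho+\phi)\big|^2\,d\rho=\eps\int|\nabla\zeta|^2\,d\sigma+O(\eps^2)\,.
\]
Moreover, any coupling $\pi$ of $m$ and $\rho$ satisfies $\int|x-y|^2\,d\pi\ge\eps\int\sd^2\,d\sigma$. Letting $\eps\to0$ in Theorem~\ref{Thm:Zero}~(i) and~(ii), and using that $\sigma$ is arbitrary, we get $\frac12\,\sd^2\le\zeta\le\frac12|\nabla\zeta|^2$.

For the upper bound, let $x_0\in K$ with $|x-x_0|=r=\sd(x)>0$. Since $\zeta(x_0)=0$ and $\Delta\zeta\le\Lambda$, the mean of $\zeta$ on $B_{2r}(x_0)$ is at most $C\,r^2$. As $\zeta$ is nonnegative and subharmonic, $\zeta(x)$ is at most $2^d$ times this mean.
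\end{proof}

\begin{cor}
Let $R_0:=\sqrt{2\,(\Lambda+1)}$. For any $w\in\mathrm H^1(e^{-\zeta}dx)$,
\begin{align}
\int\zeta\,w^2\,e^{-\zeta}&\le2\int|\nabla w|^2\,e^{-\zeta}+\Lambda\int w^2\,e^{-\zeta}\,,\label{Lyap1}\\
\int w^2\,e^{-\zeta}&\le2\int|\nabla w|^2\,e^{-\zeta}+(\Lambda+1)\int_{\{\sd\le R_0\}}w^2\,.\label{Lyap2}
\end{align}
\end{cor}

\begin{proof}
By density, we may take $w\in C_c^\infty$. An integration by parts gives
\[
\int w^2\big(|\nabla\zeta|^2-\Delta\zeta\big)\,e^{-\zeta}=2\int w\,\nabla w\cdot\nabla\zeta\,e^{-\zeta}\le\int\Big(\frac12\,w^2|\nabla\zeta|^2+2\,|\nabla w|^2\Big)e^{-\zeta}\,.
\]
With Lemma~\ref{Lem:Zeta}, this yields~\eqref{Lyap1}. Then~\eqref{Lyap2} follows from $\zeta\ge\Lambda+1$ on $\{\sd>R_0\}$.
\end{proof}

\subsection{A density estimate}

Theorem~\ref{Thm:Zero}~(iii) is a Sobolev extension property of $K$. Such properties are known to force a lower bound on the density, see~\cite{HKT}. We need the following version.

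\begin{lem}\label{Lem:Density}
There is $\delta\in(0,1)$ such that $m\big(B_r(x_0)\big)\ge\min\{M,\delta\,r^d\}$ for any $x_0\in K$ and $r>0$.
\end{lem}

\begin{proof}
Let $x_0=0$. For an interval $I\subset(0,1)$, set $A(I):=\{x:|x|/r\in I\}$. Choose $I_0$ among $(0,\frac12)$ and $(\frac12,1)$ so that $m(A(I_0))\le\frac12\,m(B_r)$. Let $I_k$ be the concentric interval of length $\frac14(1+2^{-k})$ and let $y_k:=r^{-d}\,m(A(I_k))$.

There is a function $g$ equal to $1$ on $A(I_{k+1})$ and to $0$ outside $A(I_k)$, with $|\nabla g|\le2^{k+4}/r$. The function $H$ given by Theorem~\ref{Thm:Zero}~(iii) satisfies $r^{2-d}\int|\nabla H|^2\le4^{k+4}\,y_k$. In $B_r$, each of the sets $\{H=0\}$ and $\{H=1\}$ has Lebesgue measure at least $r^d\,y_{k+1}/\Lambda$. On one of them, $H$ differs by at least $\frac12$ from its mean over $B_r$. The Sobolev--Poincar\'e inequality in $B_r$ with exponent $2+\frac2d$ therefore gives
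\[
y_{k+1}\le C\,\big(4^k\,y_k\big)^{1+1/d}\,.
\]
Hence there is $\delta\in(0,1)$ such that $y_k\to0$ whenever $y_0\le\delta$.

If $m(B_r)\le\delta\,r^d$, it follows that $m$ vanishes on an annulus $\{r_1<|x|<r_2\}$ with $0<r_1<r_2<r$. Apply Theorem~\ref{Thm:Zero}~(iii) to a function $g$ equal to $1$ on $B_{r_1}$ and to $0$ outside $B_{r_2}$. Then $H$ is constant, so that $g$ is constant $m$-a.e. Since $0\in K$, we have $m(B_{r_1})>0$, and thus $m(B_r)=M$.
\end{proof}

\subsection{Pointwise bounds}

\begin{prop}\label{Prop:Bounds}
Write $n_\infty=e^{\psi-\zeta}$. Then $\sup\psi-\inf\psi\le C$ for any $M>0$, and $|\psi|\le C$ if $M\ge1$.
\end{prop}

\begin{proof}
Up to an additive constant, $\psi=G_d*(m-n_\infty)$. We use the following comparison principle. If $D=\mathrm{const}-G_d*h$, with $h$ as in~\eqref{IBP}, and if $h>0$ a.e.\ on $\{D>0\}$, then $D\le0$. Indeed, $\int h\,D_+=-\int|\nabla D_+|^2\le0$.

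\emph{Upper bound.} Take $D=\psi-\log\Lambda$ and $h=n_\infty-m$. On $\{D>0\}$, we have $n_\infty>\Lambda\,e^{-\zeta}\ge m$. Hence $\psi\le\log\Lambda$.

\emph{Lower bound if $M\ge1$.} Let $\sigma:=e^\Delta m$ and $b:=\int_0^1e^{s\Delta}m\,ds$, so that $0\le b\le\Lambda$ and $\Delta b=\sigma-m$. By Lemma~\ref{Lem:Density} with $r=1$ and by Lemma~\ref{Lem:Zeta},
\[
\sigma\ge(4\pi)^{-d/2}\,\delta\,e^{-(\sd+1)^2/4}\ge\delta'\,e^{-\sd^2/2}\ge\delta'\,e^{-\zeta}\,,\qquad\delta':=(4\pi)^{-d/2}\,e^{-1/2}\,\delta\,.
\]
Take $D=b-\Lambda+\log\delta'-\psi$ and $h=\sigma-n_\infty$. On $\{D>0\}$, we have $n_\infty<\delta'e^{-\zeta}\le\sigma$. Hence $\psi\ge\log\delta'-\Lambda$.

\emph{Case $M\le1$.} By Lemma~\ref{Lem:Density}, $K$ is contained in a closed ball of radius $\delta^{-1/d}$, which we center at the origin. Then $|m-n_\infty|\le\Lambda\,e^{-\zeta}\le C\,e^{-|x|^2/4}$. Since $m-n_\infty$ has zero integral, its potential is bounded by a constant.
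\end{proof}

\section{The spectral gap and the free energy}\label{Sec:Gap}

\subsection{Proof of Theorem~\ref{Thm:Uniform}}

Let $f$, $G$ and $u$ be as in~\eqref{Q}, with $Q_2[f]<\infty$. For any $H\in\Hd$, Identity~\eqref{IBP} gives $Q_1[f]=\int f\,(u-H)\,n_\infty+\int\nabla G\cdot\nabla H$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{Dual}
Q_1[f]\le\int(u-H)^2\,n_\infty+\int|\nabla H|^2\,.
\end{equation}

If $M\le1$, the set $\{\sd\le R_0\}$ lies in a ball of radius $C$, on which $\zeta\le C$. Let $H$ be the constant equal to the mean of $u$ over this ball. The Poincar\'e inequality in the ball and~\eqref{Lyap2} give $\int(u-H)^2e^{-\zeta}\le C\int|\nabla u|^2e^{-\zeta}$. By Proposition~\ref{Prop:Bounds}, the weight $e^{-\zeta}$ can be replaced by $n_\infty$, so that $Q_1[f]\le C\,Q_2[f]$.

If $M\ge1$, let $H$ be given by Theorem~\ref{Thm:Zero}~(iii) with $g=u$. Proposition~\ref{Prop:Bounds} shows that $m\le C\,n_\infty$, hence $\int|\nabla H|^2\le C\,Q_2[f]$. The function $w:=u-H$ vanishes a.e.\ on $K$. Let $(x_i)$ be a maximal $1$-separated family in $K$. The balls $B_{R_0+1}(x_i)$ cover $\{\sd\le R_0\}$ with bounded overlap. In each of them $\zeta\le C$, and $w$ vanishes on a set of measure at least $\delta/\Lambda$ by Lemma~\ref{Lem:Density}. Summing the Poincar\'e inequalities in these balls and using~\eqref{Lyap2}, we obtain
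\[
\int w^2\,n_\infty\le C\int|\nabla w|^2\,e^{-\zeta}\le C\,Q_2[f]+C\int|\nabla H|^2\le C\,Q_2[f]\,.
\]
We conclude by~\eqref{Dual}.\qed

\subsection{The boundary layer}

Let $(\phi_j,M_j)$ be as in Theorem~\ref{Thm:Sharp}. We denote by $n_j$, $m_j$, $\zeta_j$, $\psi_j$ and $\sd_j$ the corresponding objects, and we write $x=(x_1,x')\in\R\times\R^{d-1}$. We need one fact from the theory of the obstacle problem, see~\cite[Theorem~II]{CKS} or~\cite[Chapter~5]{PSU}:
\begin{quote}
Let $a>0$ and let $\zeta\ge0$, $\zeta\not\equiv0$, solve $\Delta\zeta=a\,\ind_{\{\zeta>0\}}$ in $\R^d$, with at most quadratic growth. If $\limsup_{r\to\infty}r^{-d}\,|\{\zeta=0\}\cap B_r|>0$, then $\zeta=\frac a2\,(x_1)_+^2$ after a rigid motion.
\end{quote}

\begin{lem}\label{Lem:BlowUp}
Assume that $\sd_j(x_j)$ is bounded. Along a subsequence, $\log n_j(x_j+\cdot)\to\log n$ in $C^1_{\rm loc}$ and $m_j(x_j+\cdot)\to m$ in $\mathrm L^2_{\rm loc}$. For some $a\in[d,\Lambda]$, the limit is of one of the following types.
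\begin{enumerate}[label=(\alph*)]
\item $n=m=a$.
\item After a rigid motion, $m=a\,\ind_{\{x_1<0\}}$ and $n$ is a bounded function of $x_1$, determined by $a$. The function $\nu:=-n'/n$ satisfies
\begin{equation}\label{Layer}
\nu'+n=a\,.
\end{equation}
Moreover, $(n-m)^2+n\,\nu^2$ is bounded and tends to $0$ as $|x_1|\to+\infty$, uniformly with respect to $a$.
\end{enumerate}
\end{lem}

\begin{proof}
We translate $x_j$ to the origin. By~\eqref{Slow}, we may assume that $\Delta\phi_j\to a$ locally uniformly. The functions $\zeta_j$ and $\psi_j$ are locally bounded and have bounded Laplacians. Along a subsequence, they converge in $C^1_{\rm loc}$ and weakly in $\mathrm W^{2,p}_{\rm loc}$ to a function $\zeta\ge0$ with at most quadratic growth and to a bounded function $\psi$.

We have $\Delta\zeta=a$ on $\{\zeta>0\}$ and $\Delta\zeta=0$ a.e.\ on $\{\zeta=0\}$. Thus $m_j=\Delta\phi_j-\Delta\zeta_j$ converges weakly to $m=a\,\ind_{\{\zeta=0\}}$. The convergence is strong, because indicator functions which converge weakly to an indicator function converge strongly. Since $M_j\to+\infty$, Lemma~\ref{Lem:Density} shows that $\{\zeta=0\}$ has positive density at infinity. Hence either $\zeta\equiv0$, or $\zeta=\frac a2(x_1)_+^2$ after a rigid motion. In both cases, $n=e^{\psi-\zeta}$ and
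\begin{equation}\label{PsiEq}
\Delta\psi=e^{\psi-\zeta}-m\,.
\end{equation}

This equation has at most one bounded solution. Indeed, the difference $D$ of two of them is Lipschitz and satisfies $\Delta(D^2)\ge q\,\ind_{\{x_1<0\}}\,D^2$ for some constant $q>0$. The function $S(x_1):=\sup_{x'}D^2(x_1,x')$ is a continuous supremum of subharmonic functions. It is therefore convex and, being bounded, constant. Comparison in unit balls gives $D^2\le\vartheta\,S$ on $\{x_1\le-1\}$, with $\vartheta<1$. Hence $S=0$.

If $\zeta\equiv0$, uniqueness gives $\psi=\log a$, which is Case~(a). Otherwise it shows that $\psi$ depends only on $x_1$, and that $n(x_1)=a\,N(\sqrt a\,x_1)$ for a fixed profile $N$. Equation~\eqref{Layer} is then~\eqref{PsiEq}. As $x_1\to-\infty$, the translates of $\psi$ converge in $C^1_{\rm loc}$ to the solution of Case~(a), so that $n\to a$ and $\nu\to0$. As $x_1\to+\infty$, $n$ has Gaussian decay and $\nu=O(x_1)$.
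\end{proof}

\subsection{A Liouville theorem}

Given a weight $n$ and $\mu>0$, the eigenvalue problem associated with~\eqref{Q} reads
\begin{equation}\label{Eigen}
-\nabla\cdot(n\,\nabla u)=\mu\,n\,f\,,\qquad-\Delta G=n\,f\,,\qquad f=u-G\,.
\end{equation}
We introduce its energy density $\se$, a remainder $\sr$ which measures the effect of the diffusion, and an integrable weight $\varpi$:
\[
\se:=n\,|\nabla u|^2+n\,f^2+|\nabla G|^2\,,\qquad\sr:=|n\,\nabla u-m\,\nabla G|^2+n\,f^2\,,\qquad\varpi(x):=\min\big\{1,|x|^{-d-1}\big\}\,.
\]
The next lemma is the planar form of the chiral flux and of the ground state identity of~\cite[Section~3.3]{Li}.

\begin{lem}\label{Lem:Chiral}
Let $n$ be as in Lemma~\ref{Lem:BlowUp}~(b) and let $k>0$. If $h\in\mathrm L^2(\R,n^{-1}dx_1)$ and if $G\in\mathrm H^1(\R)$ solves $-G''+k^2G=h$, then, for any $u\in\mathrm H^1(\R,n\,dx_1)$,
\[
\Big(\int_\R h\,u\Big)^2\le\frac2a\int_\R\Big(\frac{h^2}n+G'^2+k^2G^2\Big)\ \int_\R n\,\big(u'^2+k^2u^2\big)\,.
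\]
\end{lem}

\begin{proof}
By density, we may take $h\in C_c^\infty(\R)$. Define $\chi$ by $n\,\chi:=G'+k\,G$. Then $n\chi$ vanishes to the right of $\supp h$ and is a multiple of $e^{kx_1}$ to the left, so that no boundary terms appear below. We have $h=-(n\chi)'+k\,n\chi$ and $\int_\R(G'^2+k^2G^2)=\int_\R n^2\chi^2$. Integrating by parts with $n'=-n\,\nu$, and then using~\eqref{Layer}, we find
\begin{align*}
\int_\R\Big(\frac{h^2}n+n^2\chi^2\Big)&=\int_\R n\,\Big(\big(\chi'-(\nu+k)\,\chi\big)^2+n\,\chi^2\Big)=\int_\R n\,\Big(\chi'^2+(k^2+k\,\nu+\nu'+n)\,\chi^2\Big)\\
&=\int_\R n\,(\chi'+k\,\chi)^2+a\int_\R n\,\chi^2\,.
\end{align*}
It remains to apply the Cauchy--Schwarz inequality to $\int_\R h\,u=\int_\R n\,\chi\,(u'+k\,u)$.
\end{proof}

\begin{prop}\label{Prop:Liouville}
Let $0<\mu<1$, let $(n,m)$ be a limit as in Lemma~\ref{Lem:BlowUp}, and let $(u,G)$ solve~\eqref{Eigen} in $\R^d$ with $\int\se\,\varpi<\infty$. Then $f=0$ in Case~(a), and $u$ is affine in Case~(b). Moreover, for any $\eps>0$ there is $L=L(\eps,\mu,d,\Lambda)$ such that
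\begin{equation}\label{ModelSmall}
\int_{B_L(x)}\sr\le\eps\int_{B_L(x)}\se\qquad\forall\,x\in\R^d\,.
\end{equation}
\end{prop}

\begin{proof}
In Case~(a), $f$ is a tempered solution of $\Delta f=(a-\mu)\,f$. Hence $f=0$ and $\sr=0$. We turn to Case~(b), and note that $\mu<1\le a/2$. In Steps~1 and~2, constants may also depend on $\mu$ and on the frequency cut-offs.

\emph{Step 1: invertibility at nonzero tangential frequencies.} Fix $0<k_0<k_1$. Let $\mathcal X$ be the Hilbert space of the pairs $X=(v,H)$ whose Fourier transforms in $x'$ are supported in $\{k_0\le|\xi'|\le k_1\}$, with
\[
\|X\|^2:=\int\big(n\,|\nabla v|^2+n\,v^2+|\nabla H|^2+H^2\big)<\infty\,.
\]
Since $n$ depends only on $x_1$, the terms without derivatives are controlled by the other ones. System~\eqref{Eigen} is associated with the symmetric bilinear form $\cB$ given by
\[
\cB(X,X):=\int n\,|\nabla v|^2-\mu\int\big(n\,(v-H)^2+|\nabla H|^2\big)\,.
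\]
Let $H_v\in\mathrm H^1(\R^d)$ solve $-\Delta H_v=n\,(v-H_v)=:h$. Then $X=X_++X_-$, where $X_+:=(v,H_v)$ and $X_-:=(0,H-H_v)$ belong to $\mathcal X$ and are $\cB$-orthogonal. Clearly $\cB(X_-,X_-)\le-C^{-1}\|X_-\|^2$. Next,
\[
Q:=\int\big(h^2/n+|\nabla H_v|^2\big)=\int h\,v\,.
\]
Plancherel's formula in $x'$ and Lemma~\ref{Lem:Chiral} with $k=|\xi'|$ give $Q\le\frac2a\int n\,|\nabla v|^2$. Therefore
\[
\cB(X_+,X_+)\ge\Big(1-\frac{2\mu}a\Big)\int n\,|\nabla v|^2\ge C^{-1}\|X_+\|^2\,.
\]
Testing $X$ against $X_+-X_-$, we obtain
\begin{equation}\label{InfSup}
\|X\|\le C\sup\big\{\cB(X,Y)\,:\,Y\in\mathcal X\,,\ \|Y\|\le1\big\}\,.
\end{equation}

\emph{Step 2: reduction to one variable.} By the Poincar\'e inequality in large balls, $\int(\se+G^2+n\,u^2)\,(1+|x|)^{-N}<\infty$ for some $N$. Let $(v,H)$ be the convolution in $x'$ of $(u,G)$ with a real Schwartz function whose Fourier transform has compact support in $\{k_0<|\xi'|<k_1\}$. This pair solves~\eqref{Eigen} and has the same weighted integrability.

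Let $\alpha:=(1+|x|^2)^{-N/2}*\beta$, where $\beta\ge0$ is a nonzero Schwartz function on $\R^d$ with compactly supported Fourier transform. Then $0<\alpha\le C\,(1+|x|)^{-N}$ and $|\nabla\alpha|\le N\alpha$. With $\alpha_R:=\alpha(\cdot/R)$, the pair $X_R:=(\alpha_Rv,\alpha_RH)$ belongs to $\mathcal X$ for $R$ large. For $Y=(\tilde v,\tilde H)\in\mathcal X$, we test~\eqref{Eigen} with $\alpha_RY$ and find
\[
\cB(X_R,Y)=\int\nabla\alpha_R\cdot\Big(n\,(v\,\nabla\tilde v-\tilde v\,\nabla v)-\mu\,(H\,\nabla\tilde H-\tilde H\,\nabla H)\Big)\le\frac CR\,\|X_R\|\,\|Y\|\,.
\]
By~\eqref{InfSup}, $X_R=0$ for $R$ large, that is, $(v,H)=0$.

Since $k_0$, $k_1$ and the convolution kernel are arbitrary, $f$, $\nabla u$ and $\nabla G$ are polynomials in $x'$ for a.e.\ $x_1$. They belong to $\mathrm L^2\big(\R^{d-1},(1+|x'|)^{-d-1}dx'\big)$, a space which contains no nonconstant polynomial. Hence they depend only on $x_1$, and the tangential components of $\nabla u$ and $\nabla G$ are constant.

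\emph{Step 3: the ordinary differential equation.} Let a prime denote $\partial_{x_1}$. By~\eqref{Eigen}, $J:=n\,u'-\mu\,G'$ is constant and $\mu\,f=-u''+\nu\,u'$. We differentiate the last identity and use~\eqref{Layer}:
\[
-u'''+\nu\,u''+(a-\mu)\,u'=J\,.
\]
Thus $w:=u'-J/(a-\mu)$ solves $-(n\,w')'+(a-\mu)\,n\,w=0$. Testing with $w\,\chi^2$ gives $(a-\mu)\int_\R n\,w^2\chi^2\le\int_\R n\,w^2\chi'^2$ for compactly supported Lipschitz functions $\chi$. As $n\,w^2$ is integrable against a negative power of $1+|x_1|$, this extends to $\chi=e^{-|x_1|/2}$. Since $a-\mu>1$, we get $w=0$. Hence $\nabla u$ is a constant vector $b$.

\emph{Step 4: proof of~\eqref{ModelSmall}.} We now have $f=b_1\,\nu/\mu$ and $\nabla G=b-\mu^{-1}\,b_1\,(a-n)\,e_1$. Distinguishing the cases $n\ge\frac12$ and $n<\frac12$, we see that $\se\ge\frac14|b|^2$ everywhere. On the other hand, $|m\,(a-n)|\le a\,|m-n|$ gives
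\[
\sr\le C\,\mu^{-2}\,|b|^2\,\big((n-m)^2+n\,\nu^2\big)\,.
\]
By Lemma~\ref{Lem:BlowUp}~(b), the mean of the last factor over $B_L(x)$ tends to $0$ as $L\to+\infty$, uniformly in $x$ and $a$.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm:Sharp}}

Assume by contradiction that $\mu_j:=\Cs(\phi_j,M_j)\to\mu<1$ along a subsequence. By Theorem~\ref{Thm:Uniform}, $\mu>0$.

\emph{Step 1: eigenfunctions.} By~\eqref{Lyap1} and Proposition~\ref{Prop:Bounds}, $\mathrm H^1(n_j\,dx)$ is compactly embedded in $\mathrm L^2(n_j\,dx)$. Since $Q_1$ is continuous for the norm of $\mathrm L^2(n_j\,dx)$, the infimum of $Q_2/Q_1$ is attained at some $f_j$ with $Q_1[f_j]=1$. Let $G_j$ and $u_j$ be the corresponding functions in~\eqref{Q}.

Up to an additive constant, any $v\in C_c^\infty(\R^d)$ is of the form $f+G_d*(f\,n_j)$ with $\int f\,n_j=0$. To see this, take $f=v-H$, where $H$ minimizes $\int\big(n_j\,(v-H)^2+|\nabla H|^2\big)$ on $\Hd$. Therefore the Euler--Lagrange equation is~\eqref{Eigen}, with $n_j$ and $\mu_j$. In particular,
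\begin{equation}\label{Weak}
\int\big(n_j\,\nabla u_j-\mu_j\,\nabla G_j\big)\cdot\nabla H=0\qquad\forall\,H\in\Hd\,.
\end{equation}
We denote by $\se_j$ and $\sr_j$ the associated densities. Note that $\int\se_j=1+\mu_j\le2$ for $j$ large.

\emph{Step 2: $\int\sr_j\to0$.} Fix $\eps>0$ and $R>1$, and let $L$ be given by Proposition~\ref{Prop:Liouville}. We claim that, for $j$ large,
\begin{equation}\label{Local}
\int_{B_L(x)}\sr_j\le2\,\eps\int\se_j(y)\,\varpi\Big(\frac{y-x}L\Big)\,dy\qquad\mbox{whenever}\quad\sd_j(x)\le R+L\,.
\end{equation}
Otherwise~\eqref{Local} fails at some points $x_j$ along a subsequence. We translate $x_j$ to the origin and multiply the eigenfunction by a constant, so that the integral on the right-hand side is $1$. We also subtract from $u_j$ and $G_j$ the mean of $G_j$ on $B_1$. By Lemma~\ref{Lem:BlowUp}, the pairs $(u_j,G_j)$ are bounded in $\mathrm H^1_{\rm loc}$. By elliptic regularity, a subsequence converges in $C^1_{\rm loc}$ to a solution of~\eqref{Eigen} for a limit $(n,m)$. This solution satisfies $\int\se\,\varpi(\cdot/L)\le1$ and $\int_{B_L}\sr\ge2\,\eps$, which contradicts~\eqref{ModelSmall}.

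Integrating~\eqref{Local} with respect to $x$ and dividing by $|B_L|$, we get $\int_{\{\sd_j\le R\}}\sr_j\le C\,\eps$. On $\{\sd_j>R\}$, we have $m_j=0$, $\zeta_j\ge R^2/2$ and $n_j\le C\,e^{-R^2/2}$. By~\eqref{Lyap1} with $w=f_j$ and Proposition~\ref{Prop:Bounds},
\[
\int_{\{\sd_j>R\}}\sr_j\le C\,e^{-R^2/2}\int n_j\,|\nabla u_j|^2+\frac2{R^2}\int\zeta_j\,f_j^2\,n_j\le\frac C{R^2}\int\se_j\,.
\]
Since $\eps$ and $R$ are arbitrary, $\int\sr_j\to0$.

\emph{Step 3: conclusion.} By Step~2, $\int f_j^2\,n_j\to0$, so that $\int|\nabla G_j|^2\to1$. Moreover,~\eqref{Weak} becomes
\begin{equation}\label{Approx}
\int m_j\,\nabla G_j\cdot\nabla H=\mu\int\nabla G_j\cdot\nabla H+o(1)\,\|\nabla H\|_{\mathrm L^2}\,,
\end{equation}
uniformly in $H\in\Hd$. With $H=G_j$, we get $\int m_j\,|\nabla G_j|^2\to\mu$. Now let $H_j$ be given by Theorem~\ref{Thm:Zero}~(iii) with $g=G_j$. Then $\nabla H_j=\nabla G_j$ a.e.\ on $\supp m_j$, and $\int|\nabla H_j|^2\le\mu+o(1)$. With $H=H_j$ in~\eqref{Approx}, we obtain in the limit $\mu\le\mu\,\sqrt\mu$. This contradicts $0<\mu<1$.\qed

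\subsection{Proof of Corollary~\ref{Cor:Nonlinear}}

After scaling, $\kappa=1$ and $M\ge1$. Theorem~\ref{Thm:Zero}~(i) extends to $n$: we apply it to the normalized restrictions of $n$ to large balls, whose electric fields converge uniformly to $\nabla c$ and whose energies converge to $\cE_\phi[n]$. We may assume that $\cI[n]<\infty$. We expand the square in $\cI[n]$, drop $\int|\nabla n|^2/n$ and integrate the cross term by parts:
\[
\frac12\,\cI[n]\ge\frac12\int n\,|\nabla(c+\phi)|^2+\int n\,(n-\Delta\phi)\ge\cE_\phi[n]-\cE_\phi[m]+\int n\log n-\Lambda\,M\,.
\]
On the other hand, $\cF[n_\infty]\ge\cE_\phi[m]+\int n_\infty\,(\psi-\zeta)\ge\cE_\phi[m]-C\,M$, by Proposition~\ref{Prop:Bounds} and~\eqref{Lyap1} with $w=1$. This proves the first assertion.

The solutions of~\cite{Li} are bounded for $t>0$, have finite second moments, and satisfy $\cF[n(t)]+\int_s^t\cI[n]\le\cF[n(s)]$. Hence $y(t):=\cF[n(t)]-\cF[n_\infty]-C\,M$ is nonincreasing and $y(t)\,\big(1+2\,(t-s)\big)\le y(s)$ for $s\le t$. Iterating this inequality on finer and finer subdivisions of $[0,t]$ gives $y(t)\le e^{-2t}\,y(0)$.\qed

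\section{Concluding remarks}

\begin{enumerate}[label=(\arabic*)]
\item We have not proved~\eqref{Conj} with the exact constant for a fixed mass. It is natural to ask whether Theorem~\ref{Thm:Main} holds with $\cE[\rho]+\int\rho\log\rho$ in place of $\cE[\rho]$. Each of the two terms satisfies the convexity inequality along some coupling, but we do not know how to find one which suits both.
\item We do not know whether the term $C\,M$ in Corollary~\ref{Cor:Nonlinear} can be removed for a general convex potential, nor whether $c_0$ in Theorem~\ref{Thm:Uniform} can be taken independent of $d$ and $\Lambda$.
\item Theorem~\ref{Thm:Main} allows singular measures. Applied in $\R^{d+1}$ to measures carried by a hyperplane, it gives the same statement for the Riesz kernel $|x|^{1-d}$ on $\R^d$.
\end{enumerate}

\end{document}
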